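# A (2+ε)-approximation for minimum-cost k-vertex-connected spanning subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$ and $\varepsilon>0$, we give a deterministic polynomial-time $(2+\varepsilon)$-approximation for the minimum-cost $k$-vertex-connected spanning subgraph problem with arbitrary nonnegative costs. The best previous ratios were 3 for $k=4,5$, 4 for $k=6,7$, and $4+\varepsilon$ for larger $k$. We also round the standard LP within a factor $2+\varepsilon$ whenever $n\ge \mathrm{poly}(k/\varepsilon)$. It follows that, for every $k$, the integrality gap of this LP tends to exactly 2 as $n\to\infty$.

## 1. Introduction

A graph is *$k$-connected* if it has more than $k$ vertices and stays connected after deleting any set of fewer than $k$ vertices. In the problem $k$-VCSS we are given a simple undirected $k$-connected graph $G=(V,E)$ on $n$ vertices with costs $c\ge0$. We seek a cheapest $k$-connected spanning subgraph, whose cost we denote by OPT.

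A *cut* is a pair $(A,B)$ of disjoint nonempty vertex sets. Its *separator* is $S=V\setminus(A\cup B)$. For $x\in[0,1]^E$, let $x(A,B)$ be the weight of the edges between $A$ and $B$, and put
$$\kappa_x(A,B)=|S|+x(A,B).$$
The standard relaxation, due to Frank and Jordán [9], is
$$\tau=\min\{c\cdot x:\ x\in[0,1]^E,\ \kappa_x(A,B)\ge k\text{ for every cut }(A,B)\}.\tag{LP}$$

### Previous results

Khuller and Raghavachari [18] asked in 1995 whether $k$-VCSS has a 2-approximation; see [3] for the history. The edge-connectivity version has one [19]. Cheriyan and Végh [5] raised the question of what ratio is achievable when $n$ is large compared with $k$. The best known ratios are as follows.

| Range | Ratio | Source |
|---|---|---|
| $k=2,3$ | 2 | Auletta, Dinitz, Nutov, Parente [1], building on [18] |
| $k=4,5$ | 3 | Dinitz, Nutov [7] |
| $k=6,7$ | 4 | Kortsarz, Nutov [20] |
| $n\ge k^3$ | 6 | Cheriyan, Végh [5]; Fukunaga, Nutov, Ravi [12] |
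| $n\ge2^{\ell-1}k^{2\ell+1}$ | $4+2/\ell$ | Nutov [23] |
| all $n,k$ | 23 | Belgi, Nutov [3] |

Even for the special case of raising the connectivity by one, the best ratios for general $k$ are 4 when $n\ge3k$ [22] and $17/3$ without this assumption [2].

### New results

**Theorem 1.** For every fixed $k$ and $\varepsilon>0$, $k$-VCSS has a deterministic polynomial-time $(2+\varepsilon)$-approximation.

**Theorem 2.** There are an absolute constant $C$ and a randomized algorithm with the following property. Given $\varepsilon\in(0,1]$ and an instance with $n\ge C(k/\varepsilon)^{34}$, it always returns a $k$-connected spanning subgraph of cost at most $(2+\varepsilon)\tau$. Its expected running time is polynomial, with exponent independent of $k$ and $\varepsilon$.

**Corollary 3.** Let $g(k,n)$ be the integrality gap of (LP) over $n$-vertex instances. Then $g(k,n)\to2$ as $n\to\infty$, uniformly over $1\le k\le n^{1/35}$.

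Theorem 1 improves the best known ratio for every fixed $k\ge4$. Both theorems apply to connectivity augmentation, by giving the existing edges cost zero.

A ratio below 2 for any fixed $k\ge2$ would give the same ratio for weighted 2-edge-connected spanning subgraphs (Section 8), which is a major open problem [11]. We do not obtain ratio exactly 2, and we do not improve the known bounds when $k$ is large relative to $n$. The exponent 34 has not been optimized.

### The idea

Our approach resembles the work of Gálvez, Sanhueza-Matamala and Soto [13] on making a cycle 3-connected. They first buy *circle components*, which are sets of chords connected under crossing, and then complete the solution. The completion can be controlled because every separating pair that survives a component lies in a single "zone" of it. In other words, each surviving cut has a side that avoids the component, so the component behaves like a root.

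We define an object with a similar property, called an *anchor*, and also use two phases. Once an anchor is bought, the completion is a rooted connectivity problem, which costs at most $2\tau$. The new work is to find anchors of negligible cost in arbitrary graphs.

To do so, we try to link $k$ vertices cheaply. Each failure exposes a small separator with two large sides. Repeated failures produce a large region with a small boundary, and we show that such a region is itself an anchor.

Controlling cuts near the root has precedents in the degree-three root of [1] and the tight pivots of [3]. Splitting along small separators follows the "recursive understanding" method of parameterized algorithms [17].

## 2. Preliminaries

We identify a spanning subgraph with its edge set and with its indicator vector. A *host* is a $k$-connected spanning subgraph $H\subseteq E$. We write $\Gamma_H(N)$ for the set of vertices outside $N$ that have an $H$-neighbour in $N$.

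A *separation* of $J\subseteq E$ is a cut $(A,B)$ with $|S|<k$ and no $J$-edge between $A$ and $B$. Thus $J$ is $k$-connected if and only if it has no separation. Every host is feasible for (LP) by Menger's theorem, and the support of a feasible vector is a host. A cut *splits* a set $R$ if $R$ meets both $A$ and $B$.

We use five known results.

**(T1) Flows.** Let $y\in[0,1]^E$ and $a\ne b$. The minimum of $\kappa_y(A,B)$ over cuts with $a\in A$ and $b\in B$ equals the maximum $a$–$b$ flow with edge capacities $y$ and unit capacities on the other vertices. If this value is at least $k$, then for any costs $c'\ge0$ the support of $y$ contains $k$ internally disjoint $a$–$b$ paths of $c'$-cost at most $c'\cdot y$. Minimum cuts and cheapest path systems can be found in polynomial time. This is max-flow min-cut together with flow integrality.

**(T2) Rooted connectivity** (Frank and Tardos [10]; see also [8]). Let $D$ be a digraph with a root $\rho$. Consider the vectors $z\in[0,1]^{\mathrm{arcs}}$ satisfying $|S|+z(A\to B)\ge k$ for every cut $(A,B)$ of $V(D)$ with $\rho\in B$. They form an integral polytope, and a cheapest integral point can be found in polynomial time.

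**(T3) Cut covering** (Kratsch and Wahlström [21], Theorem 3 of the arXiv version). There is an absolute constant $\gamma$ such that the following holds. For any digraph and vertex sets $\Sigma,\Sigma'$ of size at most $h$, there is a set $Y$ of at most $\gamma h^3$ vertices that contains a minimum $(P,P')$-vertex cut for every $P\subseteq\Sigma$ and $P'\subseteq\Sigma'$. Here a vertex cut is a set meeting every path from $P$ to $P'$, and it may intersect $P\cup P'$.

**(T4) Element reduction** (Hind and Oellermann [14]; Chekuri and Korula [4]). Fix a set of terminals in an undirected graph. Call paths *element-disjoint* if they share no edge and no nonterminal vertex. Suppose every two terminals are joined by $k$ element-disjoint paths. Then, for each edge between two nonterminals, either deleting it or contracting it preserves this property.

**(T5) Cut counting** (Karger and Stein [16]). Suppose a weighted graph on at most $n$ vertices has minimum edge cut $\lambda>0$. For each integer $\alpha\ge1$, at most $n^{2\alpha}$ bipartitions have weight at most $\alpha\lambda$.

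## 3. Anchors and their completion

**Definition.** An *anchor* in a host $H$ is a pair $(F,R)$, with $F\subseteq H$, $R\subseteq V$ and $|R|=k$, such that the following holds. If $F\subseteq J\subseteq H$ and $J$ has a separation, then $J$ has a separation that does not split $R$.

Say that $F$ *links* $R$ if $F$ contains $k$ internally disjoint paths between every two vertices of $R$. In that case $(F,R)$ is an anchor in every host containing $F$. For example, when $k=3$, a cycle together with a circle component links any three endpoints of the component's chords.

The construction in the next lemma is standard [18, 5].

**Lemma 4 (completion).** Given a host $H$, nonnegative costs $c$, and a set $R$ of $k$ vertices, one can find in polynomial time a set $J_R\subseteq H$ such that:

1. $c(J_R)\le2\,c\cdot x$ for every feasible $x$ supported on $H$;
2. $F\cup J_R$ is $k$-connected whenever $(F,R)$ is an anchor in $H$.

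*Proof.* Replace each edge of $H$ by two opposite arcs, each with the cost of the edge. Add a new vertex $\rho$ and a zero-cost arc from each vertex of $R$ to $\rho$. Let $J_R$ consist of the edges of $H$ underlying a cheapest integral point in (T2).

Given $x$, put weight $x_e$ on both copies of $e$ and weight 1 on the new arcs. Consider a cut $(A,B)$ with $\rho\in B$.

- If $B\ne\{\rho\}$, its value is at least $\kappa_x(A,B\setminus\{\rho\})\ge k$.
- If $B=\{\rho\}$, its value is $|S|+|A\cap R|\ge|R|=k$.

So this vector lies in the polytope of (T2), which proves part 1.

Suppose $(F,R)$ is an anchor and $F\cup J_R$ has a separation. Then it has a separation $(A,B)$ that does not split $R$, and by symmetry we may assume $A\cap R=\emptyset$. No chosen arc goes from $A$ to $B\cup\{\rho\}$, although $|S|<k$. This contradicts the constraints of (T2). ∎

## 4. Two sources of anchors

### A large region with a small boundary

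**Lemma 5.** Let $H$ be a host, let $N\subsetneq V$, and put $T=\Gamma_H(N)$. Suppose $|N|>\gamma(k|T|)^3$. Let $F$ be the set of $H$-edges with an end in $N$. Then there is a vertex $r\in N$ such that $(F,R)$ is an anchor in $H$ for every set $R$ of $k$ neighbours of $r$ in $H$.

*Proof.* Form a digraph on $N$ together with $k$ *source copies* and $k$ *sink copies* of each $u\in T$. Include both orientations of each $H$-edge inside $N$. For each $H$-edge $uv$ with $u\in T$ and $v\in N$, add arcs from all source copies of $u$ to $v$, and from $v$ to all sink copies of $u$.

Apply (T3) to the source copies and the sink copies. The resulting set $Y$ has size at most $\gamma(k|T|)^3$, so we can choose $r\in N\setminus Y$.

Let $F\subseteq J\subseteq H$, and let $(A,B)$ be a separation of $J$ with separator $S$. We construct a separation of $J$ whose separator avoids $r$.

If $A\subseteq N$, then every $H$-edge at $A$ lies in $J$, so $(A,B)$ is a separation of $H$. This is impossible. Hence $A\setminus N\neq\emptyset$, and likewise $B\setminus N\ne\emptyset$.

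Let $P$ be the set of source copies of $A\cap T$, and $P'$ the set of sink copies of $B\cap T$. A directed path from $P$ to $P'$ corresponds to a path of $J$ from $A$ to $B$ with interior in $N$. It therefore meets $S\cap N$. So $Y$ contains a $(P,P')$-vertex cut $X$ with
$$|X|\le|S\cap N|<k.$$
Put $X_0=X\cap N$. Since $|X|<k$, every vertex of $T$ has a source copy and a sink copy outside $X$. Consequently:

(∗) Every $H$-path from $A\cap T$ to $B\cap T$ whose interior is nonempty and contained in $N$ meets $X_0$.

Let $N_A$ be the set of vertices of $N\setminus X_0$ reachable from $A\cap T$ by an $H$-path whose vertices after the first all lie in $N\setminus X_0$. Put $N_B=N\setminus(X_0\cup N_A)$, and define
$$A'=(A\setminus N)\cup N_A,\qquad B'=(B\setminus N)\cup N_B,\qquad S'=(S\setminus N)\cup X_0.$$
These sets partition $V$. Both $A'$ and $B'$ are nonempty, and $|S'|\le|S|<k$. Moreover, no $J$-edge joins $A'$ to $B'$:

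- There is none between $A\setminus N$ and $B\setminus N$, since $(A,B)$ is a separation.
- There is none between $A'$ and $N_B$. Its end in $A'$ would lie in $(A\cap T)\cup N_A$, which would put its other end in $N_A$.
- There is none between $N_A$ and $B\setminus N$, by (∗).

Thus $(A',B')$ is a separation of $J$. Since $r\in N\setminus Y$ and $X_0\subseteq Y$, we have $r\notin S'$. All $H$-edges at $r$ belong to $J$, so the side not containing $r$ contains no $H$-neighbour of $r$. Hence $(A',B')$ does not split $R$. ∎

### Linking or splitting

For a parameter $\delta\in(0,1]$, put
$$t=\lceil k^3/\delta\rceil,\qquad q=\lfloor\gamma(4kt)^3\rfloor+1,\qquad s=q+t.\tag{1}$$
Let $Z,R\subseteq V$ with $|R|=k$. An edge set $F_0$ *guards $R$ in $Z$* if
$$\kappa_{F_0}(A,B)\ge k\quad\text{for every cut with }A\cap R\ne\emptyset\text{ and }|Z\setminus B|<s.$$

**Lemma 6.** Let $H$ be a host, and let $F_0\subseteq H$ guard $R$ in $Z$. In polynomial time one can find one of the following:

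**(a)** for every two vertices of $R$, a system of $k$ internally disjoint paths between them in $H$ whose edges outside $F_0$ cost at most $\delta c(H)/k^2$;

**(b)** a partition $V=A\cup S\cup B$ with no $H$-edge between $A$ and $B$, such that $|S|\le t$, $|A\cap Z|\ge q$ and $|B\cap Z|\ge q$.

*Proof.* Put $\eta=\delta/k^2$. Let $y$ equal 1 on $F_0$, $\eta$ on $H\setminus F_0$, and 0 elsewhere. Suppose every cut splitting $R$ has $\kappa_y\ge k$. Then (T1), with the costs of $F_0$ set to zero, gives (a).

Otherwise we find a cut $(A_0,B_0)$ that splits $R$ and has $\kappa_y(A_0,B_0)<k$. Then
$$\kappa_{F_0}(A_0,B_0)<k\qquad\text{and}\qquad\kappa_H(A_0,B_0)<k/\eta\le t.$$
The guarding property, applied to $(A_0,B_0)$ and to $(B_0,A_0)$, gives $|Z\setminus B_0|\ge s$ and $|Z\setminus A_0|\ge s$.

Let $S$ consist of the separator of $(A_0,B_0)$ and one end of each $H$-edge between $A_0$ and $B_0$. Then $|S|\le t$. Put $A=A_0\setminus S$ and $B=B_0\setminus S$. Since $Z\setminus B_0\subseteq A\cup S$, we have $|A\cap Z|\ge s-t=q$. The same argument applies to $B$. ∎

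In outcome (a), the edges outside $F_0$ of all $\binom k2$ path systems cost at most $\delta c(H)/2$ in total. In outcome (b), we have
$$\Gamma_H(Z\cap A)\subseteq S\cup(\Gamma_H(Z)\cap A),\qquad \Gamma_H(Z\cap B)\subseteq S\cup(\Gamma_H(Z)\cap B).\tag{2}$$

## 5. Fixed k: proof of Theorem 1

Assume $\varepsilon\le1$, and take $\delta=\varepsilon$ in (1). Put
$$d=s+k+2t,\qquad Q=k+2t\,d^{s+1}.$$
These are constants, and $Q\ge q$. If $n\le Q$, use exhaustive search.

Otherwise let $H$ be an optimal solution. Choose an inclusion-minimal set $N\subseteq V$ with
$$|N|\ge q\quad\text{and}\quad|\Gamma_H(N)|\le2t.$$
Such a set exists because $V$ satisfies both conditions.

In each case below, the algorithm guesses a constant number of vertices and edges. It tries all guesses for both cases and returns the cheapest $k$-connected result. It therefore suffices to analyse the correct guess.

**Case 1: $|N|\le Q$.** Guess $N$ and the set $F$ of $H$-edges with an end in $N$. There are at most $Q(Q+2t)$ such edges. Obtain $G'$ from $G$ by deleting all other edges with an end in $N$.

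Since $H\subseteq G'$, the graph $G'$ is a host, and $\Gamma_{G'}(N)=\Gamma_H(N)$. By Lemma 5, some set $R$ makes $(F,R)$ an anchor in $G'$. Guess $R$ and apply Lemma 4 in $G'$, with the costs of $F$ set to zero. The result $F\cup J_R$ is $k$-connected and costs at most
$$c(F)+2c(H\setminus F)\le2\,\mathrm{OPT}.$$

**Case 2: $|N|>Q$.** We first show that some set $F_0\subseteq H$ of constant size guards some $R$ in $N$.

Call a vertex *big* if it has at least $s+k$ $H$-neighbours in $N$. For a big vertex $v$, let $E_v$ be any $s+k$ of its $H$-edges into $N$. For a vertex $v\in N$ that is not big, let $E_v$ be all its $H$-edges. In both cases $|E_v|\le d$.

Let $H'$ be the graph on $N\cup\Gamma_H(N)$ formed by the $H$-edges that have an end in $N$ and no big end. Its maximum degree is at most $d$. Hence at most $2t\,d^{s+1}$ vertices lie within $H'$-distance $s$ of $\Gamma_H(N)$. Choose $R$ to be $k$ vertices of $N$ that are not among them.

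Let $U$ be the set of vertices within $H'$-distance $s$ of $R$. Then $U\subseteq N$ and $|U|\le kd^{s+1}$. Let $F_0$ be the union of the sets $E_v$ over

- all $v\in U$, and
- all big $H$-neighbours $v$ of non-big vertices of $U$.

Then $|F_0|\le d(d+1)|U|$, which is a constant.

*Claim: $F_0$ guards $R$ in $N$.* Let $(A,B)$ be a cut with separator $S$, with a vertex $a\in A\cap R$, and with $|N\setminus B|<s$. If $A$ contains a big vertex $v$ with $E_v\subseteq F_0$, then at least $k$ edges of $E_v$ end in $B$, and we are done. So assume that $A$ contains no such vertex. In particular, $a$ is not big.

Let $K$ be the vertex set of the component of $a$ in $H'[A\cap N]$. It contains no big vertex. Since $|K|\le|N\setminus B|<s$, the set $K$ and all its $H'$-neighbours lie in $U$. Thus every $H$-edge at $K$ belongs to $F_0$.

No vertex of $A\setminus K$ is an $H$-neighbour of $K$. A big one is excluded by our assumption. A non-big one would be an $H'$-neighbour of $K$, so it would lie in $U\subseteq N$ and hence in $K$. Therefore
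$$k\le\kappa_H\bigl(K,V\setminus(K\cup S)\bigr)=|S|+F_0(K,B)\le\kappa_{F_0}(A,B),$$
which proves the claim.

Apply Lemma 6 with $Z=N$, and suppose outcome (b) occurs. One side, say $A$, contains at most $t$ vertices of $\Gamma_H(N)$. By (2), $|\Gamma_H(N\cap A)|\le2t$. Also $q\le|N\cap A|<|N|$. This contradicts the minimality of $N$, so outcome (a) holds.

The algorithm guesses $F_0$ and $R$ and sets the costs of $F_0$ to zero. For every two vertices of $R$, it buys a cheapest system of $k$ internally disjoint paths between them in $G$. Together with $F_0$ these paths link $R$, so they form an anchor in $G$. It then completes the solution by Lemma 4. The total cost is at most
$$c(F_0)+\tfrac{\varepsilon}{2}c(H)+2c(H\setminus F_0)\le(2+\varepsilon)\,\mathrm{OPT}.\qquad∎$$

## 6. Every large host has a cheap anchor

To avoid guessing, we need guards that are cheap rather than of constant size.

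Fix a host $H$. For $r\notin W$, an *$r$–$W$ bundle* is a system of $k$ edge-disjoint paths in $H$ from $r$ to $W$ whose interiors are pairwise disjoint and avoid $W$. Their ends in $W$ may coincide. Let $\mu(r,W)$ be the least cost of a bundle. A cheapest bundle can be found by minimum-cost flow.

The next lemma is due to Chuzhoy and Khanna [6]. We include a short proof along the lines of [4].

**Lemma 7.** For every $U\subseteq V$ with $|U|\ge2$,
$$\sum_{r\in U}\mu(r,U\setminus\{r\})\le2c(H).$$

*Proof.* Take $U$ as the terminal set. Apply (T4), discarding loops, until no two nonterminals are adjacent. Each remaining nonterminal $w$ represents a connected vertex set $V_w$ of $H-U$, and these sets are disjoint.

For each $w$ with at least two terminal neighbours, choose a tree in $H$ whose leaves are exactly those neighbours and whose other vertices lie in $V_w$. Also regard each edge between two terminals as a tree. These trees are edge-disjoint and share no nonterminal. Each $r\in U$ is a leaf of at least $k$ of them, because the reduced graph has $k$ element-disjoint paths from $r$ to another terminal.

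Order the leaves of each tree cyclically by a depth-first traversal. Assign to each leaf the path to the next leaf. Every tree edge is used twice, and the paths assigned to $r$ contain a bundle from $r$ to $U\setminus\{r\}$. ∎

Keep the parameters (1), and put $m=\lceil8ks/\delta\rceil$.

**Lemma 8.** If $|Z|\ge k+sm$, then in expected polynomial time one can find $R$ and $F_0\subseteq H$ such that $F_0$ guards $R$ in $Z$ and $c(F_0)\le\delta c(H)/2$.

*Proof.* Choose disjoint sets $R,W_1,\dots,W_s\subseteq Z$ uniformly at random, with $|R|=k$ and $|W_i|=m$. Let $F_0$ be the union of cheapest $r$–$W_i$ bundles over all $r\in R$ and all $i$.

List $R$ in random order as $r_1,\dots,r_k$. Conditional on the set $W_i\cup\{r_j\}$, the vertex $r_j$ is uniform in that set. By Lemma 7, $\mathbb E\,\mu(r_j,W_i)\le2c(H)/(m+1)$. Hence
$$\mathbb E\,c(F_0)\le 2ks\,c(H)/m\le\delta c(H)/4.$$
By Markov's inequality, the cost bound holds with probability at least $1/2$. Repeat until it does.

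Now let $(A,B)$ be a cut with $r\in A\cap R$ and $|Z\setminus B|<s$. Then some $W_i$ is contained in $B$. Each path of the $r$–$W_i$ bundle has an interior vertex in the separator or an edge between $A$ and $B$. These vertices and edges are distinct for distinct paths, so $\kappa_{F_0}(A,B)\ge k$. ∎

**Theorem 9.** There is an absolute constant $C_1$ with the following property. Let $\delta\in(0,1]$, and let $H$ be a host on $n\ge C_1k^{25}/\delta^8$ vertices. In expected polynomial time one can find

- a set $F\subseteq H$ with $c(F)\le\delta c(H)$, and
- a list of at most $n$ sets of $k$ vertices,

such that $(F,R)$ is an anchor in $H$ for some $R$ in the list.

*Proof.* Put $p=\lceil2/\delta\rceil$. We have $s=O(k^{12}/\delta^3)$ and $m=O(k^{13}/\delta^4)$. So we can choose $C_1$ to ensure that
$$n\ge p(t+k+sm).$$

We maintain a family of disjoint vertex sets, called *pieces*, starting with the single piece $V$. After $j$ splits the following will hold:

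1. There are $j+1$ pieces, each of size at least $q$.
2. No $H$-edge joins two different pieces.
3. At most $jt$ vertices lie in no piece.
4. The sum of $|\Gamma_H(Z)|$ over all pieces $Z$ is at most $2jt$.

While there are fewer than $p$ pieces, take a largest piece $Z$. By properties 1 and 3, $|Z|\ge n/p-t\ge k+sm$. Apply Lemma 8 to $Z$, and then Lemma 6.

In outcome (a), let $F$ be the union of $F_0$ and all the path systems. Then $F$ links $R$ and costs at most $\delta c(H)$. Return $F$ and the single set $R$.

In outcome (b), replace $Z$ by $Z\cap A$ and $Z\cap B$. Properties 1–3 follow directly from (b), and property 4 follows from (2).

Suppose we reach $p$ pieces. By property 4, more than $p/2$ of them satisfy $|\Gamma_H(Z)|\le4t$. By property 2, different pieces have disjoint sets of incident $H$-edges. So there is a piece $N$ with $|\Gamma_H(N)|\le4t$ whose set $F$ of incident $H$-edges satisfies
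$$c(F)\le2c(H)/p\le\delta c(H).$$
Since $|N|\ge q>\gamma(4kt)^3$, Lemma 5 applies. Return $F$, and for each $r\in N$ list one set of $k$ $H$-neighbours of $r$. ∎

## 7. Rounding the LP: proof of Theorem 2

We need a host that supports a nearly optimal LP solution and is not too expensive. We obtain one by random sampling in the manner of Karger [15], with a union bound over separators.

**Lemma 10.** Let $\theta\in(0,1]$ satisfy $n^2\ge8/\theta$, and put $M=\lceil4(k+6)\theta^{-2}\ln n\rceil$. In expected polynomial time one can find a feasible solution $x'$ of (LP) such that $c\cdot x'\le(1+\theta)^2\tau$ and every nonzero coordinate of $x'$ is at least $1/M$.

*Proof.* Compute an optimal solution $x$ by the ellipsoid method, using (T1) for separation. Let $E_1=\{e:(1+\theta)x_e\ge1\}$, and set $x'_e=1$ on $E_1$. For every other edge, independently set
$$x'_e=\frac1M\,\mathrm{Binomial}\bigl(M,(1+\theta)x_e\bigr).$$
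Then $\mathbb E[c\cdot x']\le(1+\theta)\tau$. By Markov's inequality, the cost bound holds with probability at least $\theta/(1+\theta)\ge\theta/2$.

Only a cut with $|S|+E_1(A,B)\le k-1$ can be violated by $x'$. Fix such a cut, and let $w$ be the $x$-weight of the edges between $A$ and $B$ that are not in $E_1$. Feasibility of $x$ gives $w\ge1$.

The $x'$-weight of these edges, multiplied by $M$, is a sum of independent Bernoulli variables with mean $(1+\theta)Mw$. The cut can be violated only if this sum is below $Mw$. By the Chernoff bound, this has probability at most
$$\exp\Bigl(-\frac{\theta^2Mw}{2(1+\theta)}\Bigr)\le n^{-(k+6)w}.$$

It remains to count these cuts, identifying $(A,B)$ with $(B,A)$. There are at most $n^k$ choices of $S$. For each, the graph $G-S$ with weights $x$ has minimum edge cut at least $k-|S|\ge1$. Our cut satisfies
$$x(A,B)\le(k-|S|-1)+w\le(k-|S|)\,w.$$
By (T5), for each $S$ and each integer $j\ge1$, at most $n^{2j+2}$ such cuts have $j\le w<j+1$. So $x'$ is infeasible with probability at most
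$$\sum_{j\ge1}n^{k+2j+2-(k+6)j}\le\sum_{j\ge1}n^{2-4j}\le\frac2{n^2}\le\frac\theta4.$$

A trial therefore succeeds with probability at least $\theta/4$. Cost and feasibility can both be checked in polynomial time, so we repeat until a trial succeeds. ∎

**Proof of Theorem 2.** Apply Lemma 10 with $\theta=\varepsilon/10$, and let $H$ be the support of $x'$. Then $H$ is a host and $c(H)\le M\,c\cdot x'$.

Put $\delta=\theta/M$, so that $1/\delta=O(k\varepsilon^{-3}\ln n)$. The hypothesis $n\ge C(k/\varepsilon)^{34}$ gives
$$C_1k^{25}/\delta^8=O\bigl(k^{33}\varepsilon^{-24}\ln^8n\bigr)=O\bigl((n/C)^{33/34}\ln^8n\bigr).$$
For a sufficiently large absolute constant $C$, this is at most $n$. The condition $n^2\ge8/\theta$ of Lemma 10 then holds as well.

Apply Theorem 9 to obtain $F$ and a list of sets. We have $c(F)\le\delta c(H)\le\theta\,c\cdot x'$. For each $R$ in the list, compute $J_R$ by Lemma 4 in the host $H$, and test whether $F\cup J_R$ is $k$-connected. At least one test succeeds, and we return that subgraph. Its cost is at most
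$$(2+\theta)\,c\cdot x'\le(2+\theta)(1+\theta)^2\tau\le(2+10\theta)\tau=(2+\varepsilon)\tau.\qquad∎$$

## 8. The constant 2

**Proof of Corollary 3.** Apply Theorem 2 with $\varepsilon=k(C/n)^{1/34}$. This tends to zero uniformly over $k\le n^{1/35}$, which gives the upper bound.

For the lower bound we adapt the standard example for spanning trees. Take a cycle on $n-k+1\ge3$ vertices with unit costs. Add a set $K$ of $k-1$ vertices, each joined to all other vertices at cost zero. Every solution stays connected after deleting $K$, so $\mathrm{OPT}\ge n-k$.

Put $x_e=1/2$ on the cycle and $x_e=1$ elsewhere. We check feasibility for a cut $(A,B)$.

- If $K\subseteq S$, then either $|S|\ge k$, or $S=K$ and at least two cycle edges join $A$ to $B$.
- Otherwise we may assume that there are $a\in A\cap K$ and $b\in B$. If $b\in K$, there are $n-1\ge k$ internally disjoint $a$–$b$ paths of weight-one edges. If $b\notin K$, send one unit along $ab$, one through each of the other $k-2$ vertices of $K$, and half a unit through each cycle neighbour of $b$.

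In all cases $\kappa_x(A,B)\ge k$. Hence $\tau\le(n-k+1)/2$, and
$$g(k,n)\ge2-\frac2{n-k+1}.\qquad∎$$

Finally, we recall the standard reduction from weighted 2-edge-connected spanning subgraphs. Replace each vertex by a large zero-cost clique, and attach each original edge to private vertices of the two corresponding cliques. A set of original edges is then 2-edge-connected and spanning exactly when, together with the cliques, it is 2-connected. Adding $k-2$ universal vertices at zero cost turns 2-connectivity into $k$-connectivity. The cliques can be made as large as we like. So a ratio below 2 for any fixed $k\ge2$, even only for large $n$, would give the same ratio for the edge problem.
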